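# Gromov precompactness for spacetimes with a lower timelike Ricci bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Lorentzian analogue of Gromov's precompactness theorem whose only curvature hypothesis is a lower bound on timelike Ricci curvature. Diamonds $I(p,q)$ in such spacetimes are precompact in the Gromov–Hausdorff distance of Minguzzi and Suhr, provided some point $o\ll p$ has $d(o,p)$ bounded below and $d(o,q)$ bounded above. The limits are Lorentzian length spaces. We also prove versions for unbounded spacetimes and for slabs around compact Cauchy hypersurfaces. The main new estimate is a volume comparison for diamonds. Examples show why the hypotheses and the notion of convergence take this form.

## 1. Introduction

All spacetimes are smooth and globally hyperbolic, of dimension $n\ge2$ and signature $(-,+,\dots,+)$. We write $d$ for the Lorentzian distance, so that $d(x,y)>0$ exactly when $x\ll y$. The diamond $I(x,y)=I^+(x)\cap I^-(y)$ has *height* $d(x,y)$, and $|E|$ is the volume of $E$. Our curvature condition, for $\kappa\ge0$, is
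$$\operatorname{Ric}(\xi,\xi)\ge-(n-1)\kappa^2\quad\text{for all unit timelike }\xi. \tag{$R_\kappa$}$$
The case $\kappa=0$ is the strong energy condition.

For sets with bounded Lorentzian distances, $d_{GH}(X,X')$ is the infimum, over correspondences $R\subset X\times X'$, of
$$\operatorname{dis}R=\sup\{|d(x,y)-d'(x',y')|:(x,x'),(y,y')\in R\}.$$
This distance is due to Minguzzi–Suhr [MiS] and Müller [Mü], following Noldus [No]. Bykov, Minguzzi and Suhr [BMS] extended the convergence to unbounded spaces. The idea of [MiS, BMS] is that the map $x\mapsto(d(x,\cdot),d(\cdot,x))$ determines all the structure. In the bounded case it gives the *distinction metric*
$$\rho=\max(\rho^+,\rho^-),\qquad \rho^+(x,x')=\sup_y|d(x,y)-d(x',y)|,\qquad \rho^-(x,x')=\sup_y|d(y,x)-d(y,x')|.$$
It also gives a causal order: $x\le x'$ if $d(x,\cdot)\ge d(x',\cdot)$ and $d(\cdot,x)\le d(\cdot,x')$.

By a *compact Lorentzian length space* we mean a pair $(X,d)$ with the following properties:

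- $d$ satisfies the reverse triangle inequality on triples $x\ll y\ll z$;
- $\rho$ is a metric that makes $X$ compact;
- any $x\ll y$ are joined by a continuous, strictly increasing curve along which $d$ is additive.

These are bounded Lorentzian length spaces in the sense of [MiS].

### Previous results

Minguzzi and Suhr proved that uniform bounds on $d$ and on the $\rho$-covering numbers imply precompactness. They left open the problem of obtaining precompactness from a Ricci bound [MiS, §1]. The problem is also raised by Cavalletti–Mondino [CM] and Mondino–Sämann [MoS, §1]. One obstacle, noted in [McS, §5], is that the timelike Bishop–Gromov inequality does not directly give doubling for diamonds. To my knowledge, the best results under curvature hypotheses are the following.

- Mondino and Sämann [MoS, Theorem 8.9] prove precompactness for their own notion of convergence. They assume a lower bound on timelike *sectional* curvature. They also assume a compact Cauchy hypersurface with bounded diameter, bounded second fundamental form, and ambient Ricci curvature bounded below along it. They conjecture that the sectional bound can be relaxed to a Ricci bound.
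- Che, Gieger and Sämann [CGS] prove doubling for diamonds, also in nonsmooth spaces, under a lower Ricci bound *together with a global upper bound on timelike sectional curvature*. Their precompactness theorems concern generalized cones, that is, warped products.
- Ketterer [Ke] proves precompactness for generalized cones with a lower bound on the full Ricci tensor.

Not every Riemannian theorem on Ricci curvature carries over. The almost splitting theorem holds in $d_{GH}$ under timelike sectional bounds, but fails for Ricci-flat spacetimes [GGM].

### New results

Given $D>0$, put
$$N=n+(n-1)\kappa D,\qquad c_N=2^{-4N^2-8N-1}.$$

**Theorem A (volume comparison).** *Assume $(R_\kappa)$ and $0<d(x,y)\le D$. Then*
$$|I(x,y)|\ \ge\ c_N\Big(\frac{d(x,y)}D\Big)^{2N}\,\big|\{a\in J^+(y):d(x,a)\le D\}\big|.$$
*The time-reversed statement also holds.*

Let $\mathcal D(n,\kappa,\eta,D)$ be the class of nonempty diamonds $I(p,q)$, in $n$-dimensional spacetimes satisfying $(R_\kappa)$, for which some point $o$ satisfies
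$$d(o,p)\ge\eta>0,\qquad d(o,q)\le D.$$

**Theorem B (doubling and precompactness).** *Let $\Omega\in\mathcal D(n,\kappa,\eta,D)$.*

1. *For $x,y\in\Omega$ we have $|I(x,y)|\ge c_N^2\,(\eta\, d(x,y)/D^2)^{2N}|\Omega|$.*
2. *For $0<\varepsilon\le D$, the set $\Omega$ can be partitioned into at most $\exp\big(C_N(D^2/\eta\varepsilon)^{4N(N+2)}\big)$ sets of diameter at most $\varepsilon$ in its distinction metric.*
3. *Every sequence in $\mathcal D(n,\kappa,\eta,D)$ has a subsequence converging in $d_{GH}$ to a compact Lorentzian length space. The normalized volumes converge to a probability measure that is positive on every $I(x,y)$ with $x\ll y$.*

For unbounded spaces, [BMS] replaces the base point by a *generating sequence*. This is a sequence $(p^k)$ such that the diamonds $I(p^k,p^l)$ cover the space. Under a Ricci bound, the distances between these points are the only obstruction to compactness.

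**Theorem C (unbounded spacetimes).** *Let $M_j$ be $n$-dimensional spacetimes satisfying $(R_\kappa)$, with generating sequences $(p_j^k)_k$. The following are equivalent.*

1. *A subsequence GH-converges, in the sense of [BMS], to a sequenced Lorentzian length space.*
2. *Along some subsequence every $d_j(p_j^k,p_j^l)$ has a finite limit $d^{kl}$, and for every $k$ there are $l,l'$ with $d^{lk}>0$ and $d^{kl'}>0$.*

For a compact spacelike Cauchy hypersurface $\Sigma\subset M$, let $\tau$ be the signed Lorentzian distance from $\Sigma$, and put $M_T=\{|\tau|<T\}$.

**Theorem D (Cauchy slabs).** *Fix $n,\kappa,\Lambda,T$. Consider spacetimes satisfying $(R_\kappa)$ with a smooth, compact, connected, spacelike Cauchy hypersurface $\Sigma$ whose mean curvature, intrinsic Ricci curvature and diameter satisfy*
$$|H|\le\Lambda,\qquad \operatorname{Ric}_\Sigma\ge-\Lambda,\qquad \operatorname{diam}\Sigma\le\Lambda.$$
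*The class of slabs $M_T$ satisfies the conclusion of Theorem B(3).*

By the Gauss equation, the hypotheses of [MoS, Theorem 8.9] imply those of Theorem D. So Theorem D gives the conjectured relaxation from sectional to Ricci curvature, with two changes: the convergence is $d_{GH}$, and the Ricci bound on $\Sigma$ is intrinsic.

Section 8 shows the following.

- The point $o$ cannot be omitted from Theorem B.
- Theorem B does not follow from measure contraction alone.
- Theorem B(3) is false for the convergence of [MoS].
- Theorem D is false with the ambient Ricci bound in place of the intrinsic one.

We do not treat nonsmooth spacetimes, and we make no claim about the curvature of the limits.

**Method.** The geodesics towards two points $y$ and $a$ form two flows. Their relative Lorentz factor is the rate of change of $d(\cdot,a)$ along the first flow, and also the rate of change of $d(\cdot,y)$ along the second. The first description bounds its integral. The second turns that bound into a volume inequality, to which we apply De Giorgi's iteration. This resembles the way a Sobolev inequality yields lower volume bounds for Riemannian balls, as in work of Carron and Akutagawa. The volume bound then lets us control the sup norm in the embedding $x\mapsto(d(x,\cdot),d(\cdot,x))$ by an $L^1$ norm, where compactness follows by averaging.

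## 2. Preliminaries

We use the following standard facts; see [BEE], [Mc, §§2–3] and [TG].

The function $d$ is finite and continuous, and any $z\ll y$ are joined by a maximizing geodesic. The function $d(\cdot,y)$ is locally Lipschitz on $I^-(y)$. It is smooth off the timelike cut locus of $y$, which is a relatively closed null set. Off that set, its gradient is the future unit tangent of the unique maximizer to $y$.

For pairs $z\ll a$ that are not cut points of each other, let $\gamma_{z,a}:[0,1]\to M$ be the affinely parametrized maximizer from $z$ to $a$. It depends smoothly on $(z,a)$.

For a past unit timelike vector $\xi$ at $y$, put $\sigma_\xi(r)=\exp_y(r\xi)$. Let $c(\xi)$ be the supremum of the $r$ for which $\sigma_\xi|_{[0,r]}$ is defined and maximizing. In these polar coordinates the volume on $I^-(y)$ is $\Theta(r,\xi)\,dr\,d\xi$, with $0<r<c(\xi)$.

Under $(R_\kappa)$, the ratio $\Theta(r,\xi)/\sinh^{n-1}(\kappa r)$ is nonincreasing in $r$; for $\kappa=0$ the denominator is $r^{n-1}$. Since $u\coth u\le1+u$, it follows that $\Theta(r,\xi)/r^{N-1}$ is nonincreasing for $r\le\min(c(\xi),D)$. We need two consequences.

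First, suppose $0<\delta\le s$ and $s+\delta\le r\le\min(c(\xi),D)$. Then $r/r'\le2$ for $r'\in[r-\delta,r]$, so
$$\Theta(r,\xi)\le\frac{2^{N-1}}\delta\int_s^r\Theta(r',\xi)\,dr'. \tag{1}$$

Second, rescaling the radial variable about $a$, or about $z$, gives the measure contraction inequalities. For Borel $\varphi\ge0$ and $0<t<1$,
$$\int_{\{z:\,0<d(z,a)\le D\}}\varphi(\gamma_{z,a}(t))\,dz\le(1-t)^{-N}\int_{I^-(a)}\varphi, \tag{2}$$
$$\int_{\{a:\,0<d(z,a)\le D\}}\varphi(\gamma_{z,a}(t))\,da\le t^{-N}\int_{I^+(z)}\varphi. \tag{3}$$

We use De Giorgi's iteration in the following form.

**Lemma 1.** *Let $\phi:[L/4,L/2]\to(0,\infty)$ be nonincreasing, and let $B,\nu>0$. Suppose that*
$$\phi(s+2\delta)\le B\delta^{-2}\phi(s)^{1+1/\nu}\qquad\text{whenever }L/4\le s<s+2\delta\le L/2.$$
*Then $\phi(L/4)>\phi_*:=(4^{-\nu-4}L^2/B)^\nu$.*

*Proof.* Put $\phi_k=\phi(L/2-2^{-k-2}L)$. The hypothesis with $\delta=2^{-k-4}L$ gives
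$$\phi_{k+1}\le4^{k+4}BL^{-2}\phi_k^{1+1/\nu}.$$
If $\phi_k\le4^{-\nu k}\phi_*$, this yields $\phi_{k+1}\le4^{-\nu}\phi_k$. Hence $\phi_0\le\phi_*$ would force $\phi_k\to0$, contradicting $\phi_k\ge\phi(L/2)>0$. ∎

## 3. Proof of Theorem A

Put $L=d(x,y)$. Let $Z$ be a compact subset of $\{a\in J^+(y):d(x,a)\le D\}$ with $|Z|>0$. By inner regularity it suffices to prove the estimate for $|Z|$. For $z\in I(x,y)$ and $a\in Z$ we have $0<d(z,a)\le D$.

Put
$$v=d(\cdot,y),\qquad E_s=\{z\in I^+(x):v(z)>s\}.$$
For $0<s<L$, the set $E_s\subset I(x,y)$ is open, nonempty and of finite volume. Fix $L/4\le s<s+2\delta\le L/2$; then $\delta\le s$.

In Steps 1 and 2 we also fix $a\in Z$, and put
$$f=d(\cdot,a),\qquad b=-g(\nabla f,\nabla v).$$
The function $b$ is defined almost everywhere on $I(x,y)$. It is positive because both gradients are future timelike.

**Step 1: the flow towards $y$.** We claim that
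$$\int_{E_{s+\delta}}b\ \le\ \frac{2^{N-1}D}{\delta}\,|E_s|. \tag{4}$$

Use polar coordinates at $y$. The $r\in(0,c(\xi))$ with $\sigma_\xi(r)\in I^+(x)$ form an interval $(0,e(\xi))$, where $e(\xi)\le L$. On this interval $v(\sigma_\xi(r))=r$ and $\sigma_\xi'=-\nabla v$. Moreover $f\circ\sigma_\xi$ is nondecreasing with values in $[0,D]$.

By Fubini's theorem, for almost every $\xi$ the point $\sigma_\xi(r)$ avoids the cut locus of $a$ for almost every $r$. At those points $(f\circ\sigma_\xi)'=b\circ\sigma_\xi$. Therefore
$$\int_0^{e(\xi)}b(\sigma_\xi(r))\,dr\le D.$$
If $e(\xi)>s+\delta$, combining this with (1) gives
$$\int_{s+\delta}^{e(\xi)}b(\sigma_\xi(r))\,\Theta(r,\xi)\,dr\le\frac{2^{N-1}D}\delta\int_s^{e(\xi)}\Theta(r,\xi)\,dr.$$
Integration in $\xi$ proves (4).

**Step 2: the flow towards $a$.** For $0<t\le1/2$, let
$$B_a=\{z\in E_{s+2\delta}:\gamma_{z,a}(t)\notin E_{s+\delta}\}.$$
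We claim that
$$|B_a|\le 2^{2N-1}D^2\delta^{-2}\,t\,|E_s|. \tag{5}$$

By (2) and Fubini's theorem, for almost every $z\in B_a$ the point $\gamma_{z,a}(u)$ avoids the cut locus of $y$ for almost every $u$. Fix such a $z$.

The curve $\gamma_{z,a}$ stays in $I^+(x)$. So there is a first time $t_1\le t$ at which $v\circ\gamma_{z,a}=s+\delta$, and before that time the curve lies in $E_{s+\delta}$. On $[0,t_1]$ the function $v\circ\gamma_{z,a}$ is Lipschitz and drops by more than $\delta$. Since $\gamma_{z,a}'=d(z,a)\nabla f$, its derivative is $-d(z,a)\,b\circ\gamma_{z,a}$ almost everywhere. Hence
$$\delta\le D\int_0^t(b\,\mathbf 1_{E_{s+\delta}})(\gamma_{z,a}(u))\,du.$$
Integrate over $z\in B_a$ and apply (2), with $(1-u)^{-N}\le2^N$. This gives
$$\delta\,|B_a|\le 2^NDt\int_{E_{s+\delta}}b.$$
Now (5) follows from (4).

**Step 3: averaging over $a$.** Divide the pairs $(z,a)\in E_{s+2\delta}\times Z$ according to whether $\gamma_{z,a}(t)\in E_{s+\delta}$. Estimate the pairs for which this holds by (3), and the others by (5):
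$$|E_{s+2\delta}|\,|Z|\ \le\ t^{-N}|E_s|\,|E_{s+2\delta}|+2^{2N-1}D^2\delta^{-2}t\,|E_s|\,|Z|. \tag{6}$$

Put $\phi(s)=2|E_s|/|Z|$. If $\phi(L/4)>2^{-N}$, the theorem holds because $L\le D$. Otherwise we may take $t=\phi(s)^{1/N}\le1/2$. The first term on the right of (6) is then half of the left side, and we obtain
$$\phi(s+2\delta)\le4^ND^2\delta^{-2}\phi(s)^{1+1/N}.$$
Lemma 1 gives $\phi(L/4)>2^{-4N^2-8N}(L/D)^{2N}$. Since $E_{L/4}\subset I(x,y)$, Theorem A follows. ∎

## 4. From volume to covering numbers

An open causally convex subset of a spacetime, such as a diamond or a slab, is itself globally hyperbolic, with the restricted distance. The next two propositions will be applied to such subsets.

**Proposition 2.** *Let $M$ satisfy $(R_\kappa)$, with $d\le D$ and $|M|<\infty$. Let $\mu$ be the normalized volume. Let $\varepsilon>0$ and $0<w\le1$, and suppose that $\mu(I(x,y))\ge w$ whenever $d(x,y)\ge\varepsilon/2$. Then $M$ can be partitioned into at most $\exp(C_Nw^{-2N-4})$ sets of $\rho$-diameter at most $2\varepsilon$.*

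*Proof.* All norms are in $L^1(\mu)$. Put $h(z)=\mu(I^+(z))$ and $F_x=h\,\mathbf 1_{I^+(x)}$.

**Step 1: separation in $L^1$.** We claim that
$$\rho^+(x,x')>\varepsilon\quad\Longrightarrow\quad\|F_x-F_{x'}\|\ge w^2. \tag{7}$$
After exchanging $x$ and $x'$ if necessary, there is a $y$ with $d(x,y)>d(x',y)+\varepsilon$. Let $\sigma$ be a unit speed maximizer from $x=\sigma(0)$ to $y$. We cannot have $x'\ll\sigma(\varepsilon)$, since that would give $d(x',y)\ge d(x,y)-\varepsilon$. Thus
$$I(x,\sigma(\varepsilon/2))\subset I^+(x)\setminus I^+(x').$$
This diamond has measure at least $w$. On it, $h\ge\mu\big(I(\sigma(\varepsilon/2),\sigma(\varepsilon))\big)\ge w$. This proves (7).

**Step 2: averaging.** Put $t=w^2/(8N)$ and
$$G_x(z)=\int_{I^+(z)}\mathbf 1_{I^+(x)}(\gamma_{z,a}(t))\,d\mu(a).$$
Since $I^+(x)$ is a future set, $F_x\le G_x\le1$. By (2) and Fubini's theorem,
$$(1-t)^N\int G_x\,d\mu\le\int\mu(I(x,a))\,d\mu(a)=\int F_x\,d\mu.$$
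Therefore
$$\|G_x-F_x\|\le1-(1-t)^N\le w^2/8. \tag{8}$$

Push the restriction of $\mu\otimes\mu$ to $\{z\ll a\}$ forward by $(z,a)\mapsto(z,\gamma_{z,a}(t))$. By (3), the image has a density $k$ with respect to $\mu\otimes\mu$, with $0\le k\le t^{-N}$ and $\iint k\le1$. This kernel does not depend on $x$, and for almost every $z$,
$$G_x(z)=\int k(z,u)\,\mathbf 1_{I^+(x)}(u)\,d\mu(u).$$

**Step 3: sampling.** We use Maurey's empirical method. Let $\ell=\lceil256\,t^{-N}w^{-4}\rceil$. Choose $u_1,\dots,u_\ell$ independently with law $\mu$, and put
$$Q_x(z)=\frac1\ell\sum_{i=1}^\ell k(z,u_i)\,\mathbf 1_{I^+(x)}(u_i).$$
Since $\iint k^2\le t^{-N}$, the variance bound and the Cauchy–Schwarz inequality give
$$\mathbb E\|Q_x-G_x\|\le(\ell t^N)^{-1/2}\le w^2/16.$$

Let $S\subset M$ be finite, with pairwise $\rho^+$-distances greater than $\varepsilon$. For some sample, the average of $\|Q_x-G_x\|$ over $S$ is at most $w^2/16$. By Markov's inequality and (8), at least half of the points of $S$ then satisfy $\|Q_x-F_x\|\le w^2/4$.

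By (7), these points have distinct functions $Q_x$. But $Q_x$ is determined by the $\ell$ bits $\mathbf 1_{I^+(x)}(u_i)$. Hence $\#S\le2^{\ell+1}$.

So $M$ is covered by $2^{\ell+1}$ closed $\rho^+$-balls of radius $\varepsilon$. The same holds for $\rho^-$, by time reversal. Intersecting the two covers gives at most $4^{\ell+1}$ sets of $\rho$-diameter at most $2\varepsilon$. ∎

## 5. Limits and the proof of Theorem B

**Proposition 3.** *Let $M_j$ be $n$-dimensional spacetimes satisfying $(R_\kappa)$, with $d_j\le D$, finite volume, and normalized volumes $\mu_j$. Suppose that for each $\varepsilon>0$ there is $w(\varepsilon)>0$, independent of $j$, such that $\mu_j(I(x,y))\ge w(\varepsilon)$ whenever $d_j(x,y)\ge\varepsilon$. Then $(M_j)$ satisfies the conclusion of Theorem B(3).*

*Proof.* **The limit space.** This part is the precompactness criterion of [MiS]; we include the short argument.

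By Proposition 2, the spaces $(M_j,\rho_j)$ are uniformly totally bounded, and their diameters are at most $D$. By Gromov's theorem [Gr], after passing to a subsequence, they embed isometrically in one compact metric space $W$. Their closures may be assumed to converge in the Hausdorff distance to a compact set $X$.

We have
$$|d_j(x,y)-d_j(x',y')|\le\rho_j(x,x')+\rho_j(y,y').$$
Extend $d_j$ to $W\times W$ with the same Lipschitz bound. Along a further subsequence, $d_j\to d$ uniformly and $\mu_j\to\mu$ weakly, with $\mu(X)=1$. Relating nearby points of $M_j$ and $X$ shows that $d_{GH}(M_j,X)\to0$.

The reverse triangle inequality passes to the limit. So does the formula defining $\rho_j$, and hence the metric of $W$ restricts on $X$ to the distinction metric of $d$. Likewise, limits of causally related pairs are causally related in $X$. The order on $X$ is antisymmetric because $\rho$ is a metric.

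**Maximal curves.** Let $x\ll y$ in $X$. Choose $x_j\to x$ and $y_j\to y$, and for large $j$ let $\sigma_j$ be a maximizer from $x_j$ to $y_j$.

The curve $\sigma_j$ is $\rho_j$-continuous. Indeed, $(d_j(z,\cdot),d_j(\cdot,z))$ depends continuously on $z$ for pointwise convergence, and it ranges in a set that is totally bounded in the sup norm.

A subsequence of the images of $\sigma_j$ therefore converges in the Hausdorff distance to a compact connected set $\Gamma\subset X$. This set is totally ordered, with least element $x$ and greatest element $y$. If $z<z'<z''$ in $\Gamma$, antisymmetry shows that their approximants eventually occur in this order on $\sigma_j$. Hence $d(z,z'')=d(z,z')+d(z',z'')$.

For a dense sequence $(s_i)$ in $X$, the function
$$z\mapsto\sum_i2^{-i}\big(d(s_i,z)-d(z,s_i)\big)$$
is continuous and strictly increasing, as in [MiS, BMS]. It maps $\Gamma$ homeomorphically onto an interval. Its inverse is the required curve from $x$ to $y$.

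**The measure.** Put $L=d(x,y)$ and
$$K=\{z\in W:d(x,z)\ge L/4,\ d(z,y)\ge L/4\}.$$
For large $j$, this closed set contains the diamond spanned by the middle third of $\sigma_j$. Thus $\mu(I(x,y))\ge\mu(K)\ge\limsup_j\mu_j(K)\ge w(L/4)$. ∎

**Proof of Theorem B.** Let $\Omega=I(p,q)$. Every $a\in\Omega$ lies in $J^+(p)$ and satisfies $d(o,a)\le D$. Theorem A gives
$$|I(o,p)|\ge c_N(\eta/D)^{2N}|\Omega|.$$
Now let $x\ll y$ in $\Omega$. Every $a\in I(o,p)$ lies in $J^-(x)$ and satisfies $d(a,y)\le D$. The time reverse of Theorem A gives
$$|I(x,y)|\ge c_N(d(x,y)/D)^{2N}|I(o,p)|.$$
Together these prove part 1. Parts 2 and 3 follow from Propositions 2 and 3. ∎

## 6. Proof of Theorem C

We recall what is needed from [BMS]. A pair $(X,d)$ is a Lorentzian metric space if $d$ satisfies the reverse triangle inequality, distinguishes points, and is continuous for a topology in which diamonds are relatively compact [BMS, Lemma 2.3].

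Given a generating sequence, put
$$\Omega^m=\bigcup_{k,l\le m}I(p^k,p^l),\qquad K^m=\overline{\Omega^m}\cup\{p^1,\dots,p^m\}.$$
An *$(m,\varepsilon)$ quasi-correspondence* between two sequenced spaces is a compact relation between their sets $K^m$ such that:

- its distortion is less than $\varepsilon$;
- it relates the $k$-th marked points for every $k\le m$;
- on each side, its projection contains every $z$ with $d(p^k,z)\ge\varepsilon$ and $d(z,p^l)\ge\varepsilon$ for some $k,l\le m$.

GH-convergence means that, for every $m$ and $\varepsilon$, such relations with the limit exist for all large $j$. A GH-limit of sequenced Lorentzian length spaces is a Lorentzian length space [BMS, §6.5].

Statement 1 implies statement 2, because the distances between marked points converge and the limiting sequence is generating. For the converse, pass to a subsequence as in statement 2.

**Step 1: total boundedness.** Let $\rho_j^m$ be the pseudometric on $M_j$ defined like $\rho$, but with the suprema taken over $\Omega_j^m$ (and $\sup\emptyset=0$).

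Given $k,l$, choose $k'$ with $d^{k'k}>0$. For large $j$, Theorem B applies to $I(p_j^k,p_j^l)$, if it is nonempty, with $o=p_j^{k'}$ and constants independent of $j$.

For all $k,l\le m$, partition this diamond as in Theorem B(2), and add its complement in $\Omega_j^m$ as one more cell. Take the common refinement of these partitions. For large $j$, the number of cells is bounded independently of $j$.

Each cell has $\rho_j^m$-diameter at most $\varepsilon$. To see this, let $x,x'$ lie in one cell, and let $y\in\Omega_j^m$ satisfy $d_j(x,y)>0$. Then $x$ and $y$ lie in a common diamond $I(p_j^k,p_j^l)$ with $k,l\le m$. This diamond also contains $x'$, so $|d_j(x,y)-d_j(x',y)|\le\varepsilon$. The remaining cases are symmetric or trivial.

**Step 2: the limit space.** Fix a nonprincipal ultrafilter $\omega$. Let $Y_m$ consist of the sequences $(x_j)$ with $x_j\in\Omega_j^m$ for $\omega$-almost every $j$. On $Y=\bigcup_mY_m$ put
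$$d=\lim_\omega d_j,\qquad\rho^m=\lim_\omega\rho_j^m.$$
These limits are finite. By choosing points that nearly attain the suprema, we see that $\rho^m$ is the distinction pseudometric of $d$ with suprema over $Y_m$.

Let $X$ be the quotient of $Y$ in which two points are identified when all $\rho^m$ vanish on them. Give it the topology defined by the $\rho^m$, and let $X_m$ be the image of $Y_m$. Then $d$ descends to $X$, distinguishes points, and satisfies the reverse triangle inequality.

The set $X_m$ is the metric ultralimit of the sets $\Omega_j^m$ with the pseudometrics $\sum_l2^{-l}\min(1,\rho_j^l)$. Like every ultralimit, it is complete. It is totally bounded by Step 1, and hence compact.

By statement 2, each sequence $(p_j^k)_j$ defines a point $p^k\in X$. Any $x\in X$ satisfies $p_j^k\ll x_j\ll p_j^l$ for some fixed $k,l$ and $\omega$-almost every $j$. Choosing $k',l'$ with $d^{k'k}>0$ and $d^{ll'}>0$ gives $p^{k'}\ll x\ll p^{l'}$. So $(p^k)$ is generating.

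Each $I(p^k,p^l)$ is open and lies in $X_{\max(k,l)}$. It follows that every diamond is relatively compact, and that every point has a neighbourhood inside some $X_m$. On $X_m\times X_m$, the function $d$ is Lipschitz for $\rho^m$. Thus $d$ is continuous, and $X$ is a sequenced Lorentzian metric space.

**Step 3: convergence.** Fix $m$ and $\varepsilon$. Choose $m'\ge m$ such that $p_j^1,\dots,p_j^m\in\Omega_j^{m'}$ for large $j$. Partition $\Omega_j^{m'}$ into a fixed number of possibly empty cells $C_j^i$ of $\rho_j^{m'}$-diameter at most $\varepsilon/8$. Their ultralimits $C^i$ cover $X_{m'}$ and have $\rho^{m'}$-diameter at most $\varepsilon/8$. Choose a representative sequence in each nonempty $C^i$.

For $\omega$-almost every $j$ the following hold:

- $R_j=\bigcup_iC_j^i\times C^i$ is a correspondence between $\Omega_j^{m'}$ and $X_{m'}$;
- $(p_j^k,p^k)\in R_j$ for $k\le m$;
- the distances between the representatives differ from their limits by at most $\varepsilon/8$.

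For these $j$ we have $\operatorname{dis}R_j\le5\varepsilon/8$.

Suppose a point $z$ on either side satisfies $d(p^k,z)\ge\varepsilon$ and $d(z,p^l)\ge\varepsilon$ with $k,l\le m$. It has a partner under $R_j$, and the distortion bound puts that partner in the set $\Omega^m$ of the other side. Hence the closure of $R_j\cap(K_j^m\times K^m)$ is an $(m,\varepsilon)$ quasi-correspondence.

Choose $j_1<j_2<\cdots$ such that $M_{j_i}$ and $X$ have an $(m,1/i)$ quasi-correspondence for every $m\le i$. Then $M_{j_i}\to X$. By the stability theorem quoted above, $X$ is a length space. ∎

## 7. Proof of Theorem D

Constants $c,C>0$ depend only on $n,\kappa,\Lambda,T$. Write $\mathcal A$ for the Riemannian measure on $\Sigma$. The function $\tau$ is continuous and nondecreasing along future causal curves, so $M_T$ is open and causally convex. Splitting a causal curve at $\Sigma$ shows that $d\le D:=2T$ on $M_T$.

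Every $z\in I^+(\Sigma)$ is joined to a foot point on $\Sigma$ by a normal geodesic of length $\tau(z)$ with no focal point before $z$. Along it, the expansion satisfies Raychaudhuri's inequality
$$\theta'\le(n-1)\kappa^2-\theta^2/(n-1),\qquad\theta(0)\le\Lambda.$$
Thus $\theta\le\max(\Lambda,(n-1)\kappa)$, and the Jacobian of the normal exponential map is at most $C$. For Borel $S\subset\Sigma$ it follows that
$$\big|\{z:0<\tau(z)<T,\ z\text{ has a foot point in }S\}\big|\le C\mathcal A(S). \tag{9}$$
Together with its time reverse, this gives $|M_T|\le C\mathcal A(\Sigma)$.

**Lemma 4.** *If $0<L=\tau(y)<T$, then $|I^+(\Sigma)\cap I^-(y)|\ge cL^{2n+1}\mathcal A(\Sigma)$.*

*Proof.* Put $v=d(\cdot,y)$, and let
$$S_s=\{z\in\Sigma:v(z)>s\},\qquad E_s=\{z\in I^+(\Sigma):v(z)>s\}.$$
Foot points of points of $E_s$ lie in $S_s$, so $|E_s|\le C\mathcal A(S_s)$ by (9). We claim that, for $0<\delta\le s$,
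$$\int_{S_{s+\delta}}\sqrt{1+|\nabla^\Sigma v|^2}\;d\mathcal A\le\frac{2^{N-1}}\delta|E_s|. \tag{10}$$

Each past timelike geodesic $\sigma_\xi$ from $y$ meets $\Sigma$ exactly once, transversally, at a point $\Pi(\xi)=\sigma_\xi(r(\xi))$. The maps $r$ and $\Pi$ are smooth. Let $\beta(\xi)=|g(\sigma_\xi'(r(\xi)),\mathbf n)|$, where $\mathbf n$ is the unit normal of $\Sigma$. Contracting the volume form with $\sigma_\xi'$ and restricting to $\Sigma$ gives
$$\beta(\xi)\operatorname{Jac}\Pi(\xi)=\Theta(r(\xi),\xi).$$

Let $\Xi$ be the set of $\xi$ such that $r(\xi)>s+\delta$ and $\sigma_\xi$ is maximizing up to $r(\xi)$. Then $\Pi(\Xi)=S_{s+\delta}$.

By Rademacher's theorem, $v|_\Sigma$ is differentiable at almost every $z\in S_{s+\delta}$. If such a point equals $\Pi(\xi)$ with $\xi\in\Xi$, the first variation formula shows that $\nabla^\Sigma v(z)$ is the tangential part of $-\sigma_\xi'(r(\xi))$. So the integrand in (10) equals $\beta(\xi)$ at $z$.

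By the area formula, the left side of (10) is at most $\int_\Xi\Theta(r(\xi),\xi)\,d\xi$. For $\xi\in\Xi$ and $s<r<r(\xi)$ we have $\sigma_\xi(r)\in E_s$. Thus (1) proves (10).

We now use the isoperimetric inequality of Bérard, Besson and Gallot [BBG]. Under our bounds on $\operatorname{Ric}_\Sigma$ and $\operatorname{diam}\Sigma$, it implies
$$\frac{\operatorname{Per}(S)}{\mathcal A(\Sigma)}\ge c\Big(\frac{\mathcal A(S)}{\mathcal A(\Sigma)}\Big)^{1-1/n}\qquad\text{if }\mathcal A(S)\le\tfrac12\mathcal A(\Sigma).$$
Their exponent is $1-1/(n-1)$, which is stronger. For $n=2$ the inequality is immediate.

Put $\psi(s)=\mathcal A(S_s)/\mathcal A(\Sigma)$. This is positive for $s<L$. Suppose $\psi(L/4)\le1/2$. For $L/4\le s<s+2\delta\le L/2$, the coarea formula and (10) give
$$c\,\delta\,\psi(s+2\delta)^{1-1/n}\le\frac1{\mathcal A(\Sigma)}\int_{S_{s+\delta}}|\nabla^\Sigma v|\,d\mathcal A\le C\delta^{-1}\psi(s).$$
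Hence $\psi(s+2\delta)\le C\delta^{-2}\psi(s)^{1+1/n}$, and Lemma 1 gives $\psi(L/4)\ge cL^{2n}$. If instead $\psi(L/4)>1/2$, the same bound holds because $L<T$.

Finally, (10) with $s=\delta=L/8$ gives $|E_{L/8}|\ge cL\,\mathcal A(S_{L/4})$. The lemma follows. ∎

Now let $x,y\in M_T$ with $d(x,y)\ge\varepsilon$. By time symmetry we may assume that the midpoint of a maximizer from $x$ to $y$ lies in $J^+(\Sigma)$. Let $x'$ be the point on this maximizer with $d(x',y)=\varepsilon/4$. Then $\tau(x')\ge\varepsilon/4$.

Every $a\in I^+(\Sigma)\cap I^-(x')$ satisfies $d(a,y)\le D$. The time reverse of Theorem A and Lemma 4 give
$$|I(x,y)|\ge|I(x',y)|\ge c\,\varepsilon^{2N+2n+1}\mathcal A(\Sigma)\ge c\,\varepsilon^{2N+2n+1}|M_T|.$$
Proposition 3 completes the proof of Theorem D. ∎

## 8. Examples

A correspondence changes $\rho$ by at most twice its distortion, and bounded Lorentzian metric spaces are $\rho$-totally bounded. So a sequence has no convergent subsequence if, for a fixed $\varepsilon$, it contains $\varepsilon$-separated sets whose cardinalities tend to infinity.

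### 8.1. The point $o$ is needed

Anti-de Sitter space is used in [CGS] to disprove unrestricted doubling. It also disproves unrestricted precompactness.

The metric $-dt^2+\sin^2t\,dx^2$ on $(0,\pi)\times\mathbb R$ satisfies $(R_0)$. The diamonds $I((1/j,0),(\pi-1/j,0))$ have height less than $\pi$ and exhaust the spacetime. Put $z_i=(\pi/2,10i)$ and $z_i'=(2,10i)$. Then $d(z_i,z_i')=2-\pi/2$, while $d(z_l,z_i')=0$ for $l\ne i$. So these diamonds contain arbitrarily large separated sets.

### 8.2. Measure contraction is not enough

For $j\ge2$, consider the flat Lorentz–Finsler distance on $\mathbb R^2$ given by
$$d_j(x,y)=(y_1-x_1)_+^{1-1/j}\,(y_2-x_2)_+^{1/j}.$$
Straight segments are maximizing, and Lebesgue measure satisfies (2) and (3) with $N=2$. The points $o=(-1,-1)$, $p=(0,0)$ and $q=(1,1)$ satisfy $d_j(o,p)=1$ and $d_j(o,q)=2$.

Fix $k$. For $1\le i,l<k$, the distance from $(\frac14,\frac ik)$ to $(\frac34,\frac{l+1/2}k)$ is zero if $i>l$. It tends to $\frac12$ as $j\to\infty$ if $i\le l$. Since $k$ is arbitrary, the diamonds $(I(p,q),d_j)$ have no convergent subsequence.

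This differs from positive signature, where measure contraction implies precompactness. Our proof also uses the symmetry of $g$, which makes the same function $b$ appear in Steps 1 and 2 of Section 3.

### 8.3. There is no uniform cover by small diamonds

The convergence of subsets in [MoS, §3] requires, for each $\varepsilon$, covers by a bounded number of causal diamonds of height at most $\varepsilon$. We show that such covers need not exist in $\mathcal D(4,0,1,8)$.

Choose $k$ disjoint closed Euclidean balls $B_i=\bar B(x_i,r_0)$ in $B(0,1/10)\setminus\{0\}\subset\mathbb R^3$. Consider the metric of Majumdar–Papapetrou type
$$g=-U^{-2}dt^2+U^2|dx|^2,\qquad U=1+\sum_{i=1}^k\alpha\,(|x-x_i|^2+\alpha^4)^{-1/2}.$$
It is globally hyperbolic because the optical metric $U^4|dx|^2$ is complete.

Put $\chi=-\log U$. Since $\Delta U\le0$, we have $\Delta\chi\ge|\nabla\chi|^2$, with Euclidean derivatives. For a timelike vector with components $(\xi_0,\vec\xi\,)$ in the static orthonormal frame,
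$$U^2\operatorname{Ric}(\xi,\xi)=(\xi_0^2+|\vec\xi|^2)\,\Delta\chi-2(\nabla\chi\cdot\vec\xi\,)^2\ge0.$$
So $(R_0)$ holds.

Let $\alpha\to0$. Then $U\to1$ uniformly outside the interiors of the balls. The optical distance from $x_i$ to $\partial B_i$ tends to $r_0+\pi/2$, because
$$\int_0^{r_0}\frac{\alpha^2\,dr}{r^2+\alpha^4}\to\frac\pi2,\qquad\int_0^{r_0}\frac{\alpha\,dr}{\sqrt{r^2+\alpha^4}}\to0.$$
Every point of $\partial B_i$ can be joined to $0$, avoiding the interiors of the balls, by a path of Euclidean length at most $\pi/20$. Hence for small $\alpha$:

- the optical distance from $x_i$ to $\partial B_i$ lies in $(1,7/4)$;
- every point of $\partial B_i$ has optical distance less than $1/4$ from $0$;
- $U(0)\le3/2$.

Take $o=(-4,0)$, $p=(-2,0)$ and $q=(2,0)$. Then $d(o,p)\ge1$ and $d(o,q)\le8$, and the points $z_i=(0,x_i)$ lie in $I(p,q)$.

Suppose $J^+(a)\cap J^-(b)$ contains two of these points. The spatial position of $a$ lies outside one of the two corresponding balls, say $B_i$. A causal curve from $a$ to $z_i$ crosses $\mathbb R\times\partial B_i$ before time $-1$, so $a\le(-3/4,0)$. Similarly $b\ge(3/4,0)$. Therefore $d(a,b)\ge1$.

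So at least $k$ causal diamonds of height less than $1$ are needed to cover $I(p,q)$. As $k\to\infty$, no subsequence of these diamonds converges in the sense of [MoS]. By Theorem B, a subsequence does converge in $d_{GH}$.

### 8.4. An ambient bound along $\Sigma$ is not enough

By [Sw, Proposition 4.2], connected sums can be formed through arbitrarily small tunnels with an arbitrarily small loss in the lower scalar curvature bound. Attach $k$ unit three-spheres to a central one in this way. The resulting manifold $(\Sigma_k,h)$ has scalar curvature $R\ge4$ and diameter bounded independently of $k$. It contains $k$ disjoint round open hemispheres $B_i$, with centres $x_i$.

Near $\{0\}\times\Sigma_k$ put
$$g=-dt^2+h+t^2\Big(\frac R4h-\operatorname{Ric}_h\Big).$$
The slice $t=0$ is totally geodesic, and along it
$$\operatorname{Ric}_g=\frac R4\,(dt^2+h)\ge-g.$$
Over each $B_i$ the metric is $-dt^2+(1-t^2/2)h$, independently of $k$. So there are $t_0>0$, independent of $k$, and $\eta_k>0$ such that $g$ is Lorentzian and $\operatorname{Ric}_g$ is positive definite on
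$$\big((-\eta_k,\eta_k)\times\Sigma_k\big)\ \cup\ \bigcup_i\big((-t_0,t_0)\times B_i\big).$$

Let $M_k$ be the Cauchy development of $\Sigma_k$ in this open set. It satisfies $(R_0)$, and it satisfies all the hypotheses on the Cauchy hypersurface in [MoS, Theorem 8.9], uniformly in $k$.

Fix $T>0$, and choose $t_1>0$ small and independent of $k$. The points $z_i=(t_1,x_i)$ and $z_i'=(2t_1,x_i)$ lie in $(M_k)_T$. They satisfy $d(z_i,z_i')=t_1$ and $d(z_l,z_i')=0$ for $l\ne i$. Hence these slabs have no $d_{GH}$-convergent subsequence.
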